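\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Uniform elimination of newforms and Fermat equations of signature $(r,r,n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

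\begin{abstract}
We prove that, for every prime $r\ge5$, the equation
\[ x^r+y^r=3z^n \]
has no non-trivial primitive solutions once $n$ is large enough. This was known for $r=5,7,13$. The obstructing Hilbert newforms are eliminated without being computed. Relations among the $2$-power and $3$-torsion of several Frey curves are transferred to these forms, and then played against Kronecker's theorem on roots of unity.

The proof covers an explicit infinite family of coefficients for each $r\ge11$. It also shows that if $r\ge 11$ and $2$ has even order modulo $r$, then for large primes $p$ every non-trivial primitive solution of $x^r+y^r=z^p$ has $z$ prime to $2r$.
\end{abstract}

\maketitle

\section{Introduction}

Let $r\ge5$ be a prime and $d$ a positive integer. An integer solution $(a,b,c)$ of
\begin{equation}\label{E:main}
x^r+y^r=dz^n
\end{equation}
is called non-trivial if $abc\ne0$, and primitive if $\gcd(a,b)=1$. For $d=1,3$ and $n\ge2$, the latter is the same as $\gcd(a,b,c)=1$. Billerey, Chen, Demb\'el\'e, Dieulefait and Freitas \cite{BCDDF} (see also \cite{BCDDF2}), completing \cite{BCDF}, showed that there are no such solutions when $d=3$, $r=13$ and $n\ge2$. The same is known for $r=5$ by \cite{BCDF} and for $r=7$ by \cite{DarmonII}. These proofs depend on computing spaces of Hilbert newforms, so they treat one small $r$ at a time.

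Much less is known for arbitrary $r$. Freitas and Najman \cite{FN} exclude the solutions with $2\mid a+b$ or $r\mid a+b$, for infinitely many $d$ and a positive density of prime exponents. Kara, Mocanu and \"Ozman \cite{KMO} treat all large prime exponents, assuming a form of the Frey--Mazur conjecture. The closest unconditional result is a recent theorem of Freitas \cite{Fr26}. For each $r\ge11$ it rules out all large prime exponents, provided that $d$ is divisible by every prime in a certain finite set and by no prime congruent to $0$ or $1$ modulo $r$. That set is defined in terms of the newforms to be eliminated, and the theorem requires $3\nmid d$.

In this paper we treat $d=3$ for every $r$. Let $L=\Q(\zeta_r)$, and let $K$ be its maximal real subfield. We use a Frey curve $E/K$ whose $2$-division field is $L$. For a large prime exponent, level lowering replaces $E$ by an elliptic curve $E'/K$ with good reduction outside $2rd$. If the $2$-division field of $E'$ is again $L$, then $E'$ has a Legendre parameter $\nu$ of absolute value $1$ at every complex place. If moreover no prime dividing $2d$ splits in $L/K$, then $\nu$ is a root of unity, and $E'$ cannot have the required multiplicative reduction at the primes dividing $d$. Two difficulties stand between this observation and a theorem.

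The first is that $E'$ might have all its $2$-torsion defined over $K$. This can only happen when $r\mid c$. In Section~\ref{S:parity} we show that $c$ is then odd. In Section~\ref{S:inertia} we compute inertial fields at $2$, and in Section~\ref{S:quadratic} we use them to find a curve isogenous to $E'$ with $2$-division field $L$.

The second is that the primes above $2$ and $3$ may split in $L/K$. In Section~\ref{S:cubic} we use an auxiliary Frey curve, supersingular at $3$, to determine the discriminant of $E'$ modulo $3$-adic cubes. Section~\ref{S:proof} shows that the answer is incompatible with the factorization of $\nu$.

The outcome is the following.

\begin{theorem}\label{T:main}
Let $r\ge5$ be any prime. There is an effectively computable constant $B(r)$ such that
\[ x^r+y^r=3z^n \]
has no non-trivial primitive solutions if $n$ has a prime factor greater than $B(r)$. Moreover, it has only finitely many non-trivial primitive solutions $(a,b,c,n)$ with $n\ge2$, and so none for $n$ large.
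\end{theorem}

We deduce this from a result for more general coefficients.

\begin{theorem}\label{T:general}
Let $r\ge11$ be a prime, and let $d>1$ be an odd integer with no prime factor congruent to $0$ or $1$ modulo $r$. Let $\Sigma$ be the set of primes dividing $2d$ whose multiplicative order modulo $r$ is odd. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item $\Sigma$ is empty;
\item $3\mid d$, and the orders of the primes in $\Sigma$ have a common divisor greater than $1$;
\item $3\mid d$ and $\Sigma\subseteq\{2,3\}$.
\end{enumerate}
Then $x^r+y^r=dz^p$ has no non-trivial primitive solutions for primes $p$ exceeding an effectively computable constant $B(r,d)$.
\end{theorem}

If $r-1$ has at most one odd prime factor, then (a) or (b) holds whenever $3\mid d$. For instance, when $r=13$ the theorem applies to every odd multiple of $3$ with no prime factor congruent to $0$ or $1$ modulo $13$. Section~\ref{S:one} gives an application to $d=1$.

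One expects that $x^r+y^r=3z^n$ has no non-trivial primitive solutions for any $n\ge2$, and that (a)--(c) are unnecessary. We prove neither statement. In particular, our method says nothing about the small exponents settled in \cite{BCDDF,BCDF,DarmonII}, and for $r=5,7$ we quote those results. For $r\ge11$ no machine computation is needed.

\section{The elimination step at test primes}\label{S:test}

From now on $r\ge11$, $g=(r-1)/2$ and $\zeta=\zeta_r$. Let $\fr$ be the prime of $K$ above $r$. For $x\in K$, let $x_i$ be its conjugate under $\zeta\mapsto\zeta^i$. We use the same notation for curves. We write $x\sim y$ if $xy\in K^{\times2}$. Put
\[ \omega=\zeta+\zeta^{-1},\qquad \pi=2-\omega,\qquad \eta=2+\omega. \]
Then $\pi$ is a totally positive generator of $\fr$, $L=K(\sqrt{-\pi})$, and $\eta$ and $\pi_i/\pi$ are squares of units of $K$. For distinct $i,j\in\{1,\dots,g\}$, the element $\omega_i-\omega_j$ generates $\fr$. It has trace zero, so it has conjugates of both signs.

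Let $d\ge1$ be odd, with no prime factor congruent to $0$ or $1$ modulo $r$. Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{E:main} with $n=p$ prime, and assume that
\[ d>1\qquad\text{or}\qquad \gcd(c,2r)>1. \]
Throughout, $p$ exceeds an effective constant depending only on $r$ and $d$, which we enlarge finitely many times.

Put $\phi=a^2+\omega ab+b^2$, so that $dc^p=(a+b)\phi_1\cdots\phi_g$. The following facts are standard (see \cite[\S2]{Recipes}). The factors are pairwise coprime away from $\fr$. A prime $\fq\ne\fr$ dividing $\phi$ lies above a prime congruent to $1$ modulo $r$; hence $p\mid v_\fq(\phi)$, and $d\mid a+b$. The conditions $r\mid c$, $r\mid a+b$ and $\fr\mid\phi$ are equivalent, and they imply $v_\fr(\phi)=1$.

We write $W(\alpha,\beta)$ for the curve $y^2=x(x^2+\alpha x+\beta)$, and put $\delta=\alpha^2-4\beta$. Thus
\[ \Delta=16\beta^2\delta,\qquad c_4=16(\beta+\delta),\qquad j=256(\beta+\delta)^3/\beta^2\delta. \]
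Its quotient by $(0,0)$ is $\widehat W=W(-2\alpha,\delta)$, for which $(\beta,\delta)$ becomes $(\delta,16\beta)$.

Our main Frey curve is
\[ E=W\bigl(\pi(a-b),\,\pi\phi\bigr),\qquad \delta(E)=-\pi\eta(a+b)^2. \]
For $i\ne j$ and a choice of sign, put $\theta=\pm2-\omega$ and $\gamma=\omega_i-\omega_j$, and define
\[ F=F^\pm_{ij}=W\bigl(2(a\pm b),\,\theta_j\phi_i/\gamma\bigr),\qquad \delta(F)=-4\theta_i\phi_j/\gamma. \]
Both formulas for $\delta$ follow from $\phi=(a\pm b)^2-\theta ab$. These curves are instances of the recipe for signature $(p,p,2)$ in \cite{BS}, and curves of the second kind appear in \cite[\S5]{Recipes}. Choose units $\xi(i)=\xi^\pm(i)$ of $K$ with $\xi(i)^2=\pi_i\theta_i/\pi\theta$, and put $\kappa=\kappa^\pm=\theta_i\theta_j/\gamma\pi\theta$. Then
\begin{equation}\label{E:kappa}
\beta(F)=\kappa\,\frac{\pi_i\phi_i}{\xi(i)^2},\qquad \delta(F)=-4\kappa\,\frac{\pi_j\phi_j}{\xi(j)^2},\qquad \kappa^+\sim\gamma,\qquad\kappa^-\sim-\pi\gamma.
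\end{equation}

\begin{lemma}\label{L:reduction}
\begin{enumerate}[\rm(1)]
\item Away from $2r$, the models of $E$ and $F$ are minimal and semistable. Their discriminants have valuation divisible by $p$ away from $2rd$. The curve $F$ has good reduction at the primes dividing $d$.
\item If $\fq\mid d$ or $\fq\mid\gcd(c,2r)$, then $v_\fq(j(E))$ is negative and prime to $p$.
\item If $r\nmid c$, then $E$ has potentially good reduction at $\fr$, and inertia acts through a cyclic group of order $4$. If $r\mid c$, then $F^-_{ij}$ has good reduction at $\fr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from $2r$, the elements $\beta$ and $\delta$ are integral and coprime, which gives (1). In (2), the valuation is $-2v_\ell(d)-2pv_\ell(c)$ above a prime $\ell\mid d$, it is $8-2pv_2(c)$ above $2$, and it is $r-(r-1)pv_r(c)$ at $\fr$. In (3), we have $v_\fr(\beta)=v_\fr(\delta)=1$ in the first case and $v_\fr(\beta)=v_\fr(\delta)=0$ in the second.
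\end{proof}

All newforms below are Hilbert newforms over $K$ of parallel weight $2$ and trivial character. We use the following known results.
\begin{enumerate}[(i)]
\item Every elliptic curve over $K$ is modular, since $K$ is abelian and unramified at $3,5,7$ \cite{Yo}.
\item For $p$ above an effective bound depending on $K$, an elliptic curve over $K$ which is semistable at $p$ has irreducible $p$-torsion \cite[Theorem 6]{FS}.
\item For such $p$, an irreducible mod $p$ representation which arises from a newform of level squarefree at $p$, and is finite at $p$, also arises from a newform of the following level. One deletes the primes above $p$, and the primes which divide the level exactly once and at which the representation is unramified. This is due to Fujiwara, Jarvis and Rajaei; see \cite[Theorem 7]{FS} and its proof.
\item A newform with rational eigenvalues which is in the discrete series at some finite place corresponds to an elliptic curve over $K$ \cite[Theorem 8]{FS}.
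\end{enumerate}

Let $W$ be one of our Frey curves. By (i)--(iii), $\rhobar_{W,p}$ arises from a newform $f_W$ of level dividing $2^8\fr^2d$. Thus $f_W$ lies in a finite set depending only on $r$ and $d$. Each prime dividing $d$ divides the level of $f_E$ exactly once, and the level of $f_F$ is supported on $2r$.

Fix a prime $\fp\nmid 2r$ of $K$ not dividing the level of $f_W$. Modulo a prime above $p$, the eigenvalue $a_\fp(f_W)$ is congruent to $a_\fp(W)$ if $W$ has good reduction at $\fp$, and to $\pm(N\fp+1)$ otherwise. All its conjugates have absolute value at most $2\sqrt{N\fp}$ by \cite{Bl}. So, for $p$ large in terms of $r$, $d$ and $\fp$,
\begin{equation}\label{E:test}
W\text{ has good reduction at }\fp\quad\text{and}\quad a_\fp(W)=a_\fp(f_W).
\end{equation}
We apply \eqref{E:test} only to primes selected, usually by Chebotarev's theorem, in terms of $r$, $d$, the finitely many newforms, and fixed models of the elliptic curves attached to them. We call these \emph{test primes}. They form a finite computable set which does not depend on the solution. For example, an irrational eigenvalue would violate \eqref{E:test} at a test prime, so $f_W$ has rational eigenvalues. This device and the next lemma go back to Mazur; see \cite{FS}.

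\begin{lemma}\label{L:partner}
Suppose that for some $\fq\mid2rd$ the image of inertia $\rhobar_{W,p}(I_\fq)$ is non-abelian or has order divisible by $p$. Then $f_W$ corresponds to an elliptic curve $W'/K$ with a rational point of order $2$. If $W$ has potentially good reduction at a prime $\fq\mid2r$, then so does $W'$, and $K_\fq^{un}(W[3])=K_\fq^{un}(W'[3])$.
\end{lemma}

\begin{proof}
At a principal series place of $f_W$, inertia acts through a finite abelian group independent of $p$. So (iv) applies. At test primes $W'$ has an even number of points. Hence $\Gal(K(W'[2])/K)$ has no element of order $3$, and it fixes a point of order $2$.

If $v_\fq(j(W'))<0$, then this valuation is prime to the large prime $p$, so $p$ divides the order of $\rhobar_{W',p}(I_\fq)\cong\rhobar_{W,p}(I_\fq)$. This is impossible if $W$ has potentially good reduction. Finally, in the case of potentially good reduction, the $3$-torsion and the $p$-torsion generate the same extension of $K_\fq^{un}$ by \cite[\S2]{ST}.
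\end{proof}

By Lemma~\ref{L:reduction}(2) we obtain the \emph{obstructing curve} $E'=W(\alpha',\beta')$, defined up to isogeny, with invariants $\delta'$ and $\Delta'$. It has good reduction outside $2rd$, multiplicative reduction at the primes dividing $d$, and potentially multiplicative reduction at the primes dividing $\gcd(c,2r)$. Its conjugate $E'_i$ plays the same role for $E_i$.

\section{A parity result from a Frey abelian variety}\label{S:parity}

The goal of this section is the following.

\begin{proposition}\label{P:parity}
If $r\mid c$, then $c$ is odd, and hence $ab$ is even.
\end{proposition}

We use a version of Darmon's Frey variety $J^+_{r,r}$, and follow him in proving modularity by the theorem of Skinner and Wiles \cite{Darmon}. Let $X/\Q$ be the smooth projective curve
\[ y^r=x\Bigl(\frac{x-a^r}{x+b^r}\Bigr)^2, \]
which has genus $r-1$. The involution $\iota(x,y)=(-a^rb^r/x,\,-a^3/by)$ inverts the automorphism $[\zeta]:y\mapsto\zeta y$. Hence $J=(1+\iota)\Jac(X)$ has dimension $g$, and $[\zeta]+[\zeta]^{-1}$ gives it real multiplication by $\calO_K$ over $K$. We get a compatible system $\rho_{J,\fP}:G_K\to\GL_2(K_\fP)$ with cyclotomic determinant. Put $S=a^r+b^r$.

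\begin{lemma}\label{L:J}
Let $\ell\ne r$ be a prime.
\begin{enumerate}[\rm(1)]
\item If $\ell\nmid S$, then $J$ has good reduction at $\ell$.
\item If $\ell\mid S$, then $J$ has purely toric reduction at $\ell$. If also $\ell\nmid d$, then $J[p]$ is unramified at $\ell$ (finite, if $\ell=p$).
\item If $r^3\mid S$, then $J$ has potentially purely toric reduction at $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to prove the same statements for $\Jac(X)$.

(1) If $\ell\nmid ab$, the four branch points stay distinct and $X$ has good reduction. If $\ell\mid a$, the coordinates $x$ and $x/a^r$ give two reduced components of the special fibre of a model of $X$. Each is a cyclic cover of degree $r$ with three branch points, so has genus $g$. These genera add up to the genus of $X$, so the Jacobian has good reduction. If $\ell\mid b$, use $x$ and $x/b^r$.

(2) The coordinates $x$ and $z=(x+b^r)/S$ define a model of $\mathbb P^1$ with one node, of thickness $v_\ell(S)$. The cover is \'etale over the node. So the special fibre of the normalization in $X$ consists of the rational curves $y^r=x$ and $y^r=-b^r(1-1/z)^2$, meeting in $r$ nodes of that thickness. The reduction is therefore purely toric, and the monodromy pairing is divisible by $v_\ell(S)$. If $\ell\nmid d$, then $p\mid v_\ell(S)$, which gives the assertion on $p$-torsion.

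(3) Consider the point of the $r$-adic Berkovich line given by the disc $|x+b^r|\le|r|^{3/2}$. It lies on the segment joining the branch points $0$ and $-b^r$. At this point $(-y/b)^r=1+u$ with $|u|\le|r|^{3/2}<|r|^{r/(r-1)}$, so $1+u$ is an $r$th power. The point thus has $r$ preimages, while each end of the segment has one. The preimage of the segment has first Betti number at least $r-1$, so $X$ is potentially a Mumford curve.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:parity}]
Suppose that $2r\mid c$. By Lemma~\ref{L:J}(3), each $\rho_{J,\fP}$ is locally at $\fr$ a quadratic twist of an extension of the trivial character by the cyclotomic character.

We first show that $J$ is modular. The kernel of $1-[\zeta]$ on $\Jac(X)$ is generated by differences of ramification points, and these are rational. So $G_L$ acts unipotently on $J[r]$, and $\rhobar_{J,\fr}^{ss}=1\oplus\chi_r$, where the mod $r$ cyclotomic character $\chi_r$ cuts out $L/K$. Also, $\rho_{J,\fr}$ is absolutely irreducible, since it is semisimple and inertia above $2$ acts by non-trivial unipotents. Now \cite[Theorem A]{SW} gives the modularity of an irreducible, finitely ramified, residually reducible, nearly ordinary representation of weight $2$ over a real abelian field, under the following conditions. The ratio of the two residual characters must be totally odd, be non-trivial locally at each place above the residue characteristic, and cut out an abelian extension of $\Q$. The character $\chi_r$ satisfies all three.

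Next let $\fP\mid p$, and suppose that $\rhobar_{J,\fP}\otimes\overline\F_p$ has a one-dimensional constituent $\vartheta$. Then $\vartheta^2$ is unramified away from $p$. Above $p$, the restriction of $\vartheta$ to inertia is a product of fundamental characters with exponents $0$ or $1$ \cite[Corollaire 3.4.4]{Ra}. Fix a prime $q\nmid2rd$ which splits completely in $K$, and take the primes above it as test primes. Then $E$ has good reduction above $q$, so $q\nmid S$. Choose $\fq\mid q$ and $m\ge1$ with $\fq^m=(x)$ principal. By class field theory, an eigenvalue $\varpi$ of Frobenius at $\fq$ on $J$ satisfies
\[ \varpi^{2m}\equiv\prod_{i=1}^g x_i^{2n_i},\qquad n_i\in\{0,1\}, \]
modulo a prime above $p$. Both sides lie in finite sets independent of the solution, so they are equal. The right side is a positive real number, so it equals $|\varpi|^{2m}=q^m$. But its valuation at $\fq$ is $0$ or $2m$. Hence $\rhobar_{J,\fP}$ is absolutely irreducible.

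By Lemma~\ref{L:J} and level lowering, $\rhobar_{J,\fP}$ arises from a newform $f$ of level dividing $\fr^2d$. At a prime $\fq\mid2$ the variety $J$ has toric reduction, so $a_\fq(f)\equiv\pm(N\fq+1)$ modulo a prime above $p$. As in \eqref{E:test}, this is impossible for large $p$.
\end{proof}

\section{An image of inertia argument at $2$}\label{S:inertia}

Let $k=\Q_2^{un}$, with valuation $v$. Every unit of $k$ is a cube, and can be written as $u=x^2(1+2y)$ with $x$ a unit and $y$ integral. Put $\cl u=y\bmod2\in\overline\F_2$. This defines a homomorphism whose kernel is the group of square units, and $\cl{-1}=1$. If $u$, $u'$ and $u+u'$ are units, then in $\overline\F_2$ we have
\begin{equation}\label{E:add}
(u+u')\cl{u+u'}=u\cl u+u'\cl{u'}+\sqrt{uu'}.
\end{equation}

Let $W=W(2s,\beta)$ be an elliptic curve over $k$, and put $\beta^*=\delta/4=s^2-\beta$. Let $M$ be the splitting field of its $3$-division polynomial
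\begin{equation}\label{E:div}
\Psi(x)=3(x^2+\beta)^2+8sx^3-4\beta^2.
\end{equation}
The field $M$ is unchanged by quadratic twists. If $[M:k]=4$, then $\Gal(k(W[3])/k)\subset\SL_2(\F_3)$ is the quaternion group, and $M$ is the fixed field of its centre.

When $\beta$ and $\beta^*$ are units, put $P=\cl\beta$ and $Q=\cl{\beta^*}$. Then
\begin{equation}\label{E:PQ}
\beta P+\beta^*Q=\sqrt{\beta\beta^*}.
\end{equation}
This follows from \eqref{E:add} if $s$ is a unit, and from $\beta^*\equiv-\beta\pmod4$ otherwise. We define
\[ \Phi_W(T)=T^3+PQ\,T+P^3\beta/\beta^*+Q^3\beta^*/\beta\in\overline\F_2[T]. \]

\begin{lemma}\label{L:M}
\begin{enumerate}[\rm(1)]
\item If $\beta$ and $\beta^*$ are units, then $\Phi_W$ depends only on $M$, and $[M:k]=4$ if and only if $\Phi_W(0)\ne0$.
\item If $[M:k]=4$ and $v(\beta)$, $v(\beta^*)$ are even, then $v(\beta)=v(\beta^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
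By Euler's solution of the quartic, $M$ is generated over $k(\Delta^{1/3})$ by the square roots of the three values of $c_4-12\Delta^{1/3}$, whose product is $c_6^2$. In both (1) and (2), $\Delta=64\beta^2\beta^*$ is a cube in $k$. The three values are
\[ 16\beta(1+e)(1-2e)^2,\qquad e^3=\beta^*/\beta. \]

In (2), $v(e)$ is even. If it is non-zero, the three values agree modulo squares. They are then all squares, so $M=k$, a contradiction.

In (1), at least two of the elements $\beta(1+e)$ are units, and the square roots of any two such units generate $M$. For these, $\cl e=P+Q$, \eqref{E:add} and \eqref{E:PQ} give
\[ \cl{\beta(1+e)}=\frac{P+eQ+\sqrt e}{1+e}=P/e+Qe. \]
The three elements $P/e+Qe$ have sum zero and are the roots of $\Phi_W$. So they generate the subgroup of $\overline\F_2$ attached to $M$ by Kummer theory. A group of order at most $4$ determines, up to order, any triple of generators with sum zero. It has order $4$ exactly when all three are non-zero.
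\end{proof}

The field $M$ does not see twists, but the full $3$-division field does.

\begin{lemma}\label{L:twist}
Suppose that $s,\beta,\beta^*$ are units and $[M:k]=4$. Let $\widetilde W=W(2s,\tilde\beta)$ with $\tilde\beta\equiv\beta\pmod4$. If the twist of $W$ by $t$ and the twist of $\widetilde W$ by $\tilde t$ have the same $3$-division field, then $v(t)\equiv v(\tilde t)\pmod2$.
\end{lemma}

\begin{proof}
Let $(x,y)\in W$ have order $3$, so that $x$ is a unit. The duplication formula gives $4xy^2=(x^2-\beta)^2$. So the $3$-division field of the twist by $t$ is $M(\sqrt{tx})$, and similarly for $\widetilde W$. By \eqref{E:div} we have $v(x^2+\beta)=1$. Hence
\[ \widetilde\Psi(x)=(\tilde\beta-\beta)(6x^2-\beta-\tilde\beta) \]
has valuation at least $4$, and some root $\tilde x$ of $\widetilde\Psi$ satisfies $v(\tilde x-x)\ge1$. It follows that $t\tilde t\in(1+2\calO_M)M^{\times2}$.

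The units of $k$ also lie in this group. So if $v(t\tilde t)$ is odd, then $M(\sqrt2)=M(\sqrt u)$ with $u\in1+2\calO_M$. If $\varpi$ is a uniformizer of $M$, then $(\sqrt u-1)/\varpi^2$ is integral, so the discriminant exponent of $M(\sqrt2)/M$ is at most $4$. On the other hand, the three quadratic characters of $M/k$ have conductor exponent $2$, and the other four of $M(\sqrt2)/k$ have conductor exponent $3$. By the conductor-discriminant formula, the exponent in question is $18-2\cdot6=6$. This is a contradiction.
\end{proof}

We apply this to the Frey curves. \emph{In the rest of this section $ab$ is even.} Put $\epsilon=ab/2\bmod2$. A prime $\fq\mid2$ gives an embedding $K\subset k$, under which $\cl\pi=1$ and $\cl{\phi_i}=\epsilon\omega_i$. The curves $E$ and $F$ have potentially good reduction at $\fq$, and $v_\fq(\Delta(E))=4$. We will use twice that a sum of an odd number, less than $r$, of $r$th roots of unity is non-zero modulo some prime above $2$.

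\begin{lemma}\label{L:four}
For some $\fq\mid2$, the image of $I_\fq$ on $E[3]$ contains an element of order $4$.
\end{lemma}

\begin{proof}
If this fails at $\fq$, then $I_\fq$ stabilizes a line. So $3(x^2+\beta)^2=4(\beta^2-\alpha x^3)$ for some unit $x\in k$, where $\alpha\equiv\beta\equiv\omega\pmod2$ are the coefficients of $E$. Write $-\beta=x^2(1+2y)$. Then $y\equiv\epsilon\omega$ and $y^2\equiv1+\alpha/x$. Squaring gives $1+\omega+\epsilon\omega_4\equiv0\pmod\fq$, which cannot hold for all $\fq\mid2$.
\end{proof}

For $F=F_{ij}^\pm$, the elements $s,\beta,\beta^*$ are units and $\beta^*/\beta\equiv\omega_i/\omega_j$. Put
\[ \lambda=\frac{\sqrt{\omega_i}}{\sqrt{\omega_i}+\sqrt{\omega_j}}\in\overline\F_2\setminus\{0,1\}. \]
By \eqref{E:kappa}, $P=\cl\kappa+1+\epsilon\omega_i$ and $Q=\cl\kappa+\epsilon\omega_j$. Substituting in \eqref{E:PQ} yields
\begin{equation}\label{E:classes}
\cl\kappa=1+\lambda,\qquad P=\lambda+\epsilon\omega_i,\qquad Q=1+\lambda+\epsilon\omega_j.
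\end{equation}

\begin{lemma}\label{L:Phi}
\begin{enumerate}[\rm(1)]
\item If $\epsilon=0$, then $\Phi_F=T^3+\lambda(1+\lambda)(T+1)$ at every $\fq\mid 2$.
\item If $\epsilon=1$ and $(i,j)=(1,2)$, then at some $\fq\mid2$ we have $\Phi_F(0)\ne0$ and $PQ\ne\lambda(1+\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $P+Q=1$ and $\beta^*/\beta=P^2/Q^2$, which gives the formula. In (2), put $w=\sqrt\omega$. Then $\omega_2=w^4$ and $\lambda=1/(1+w)$, and \eqref{E:classes} gives
\[ PQ=\lambda(1+\lambda)+w^3(1+w^3),\qquad \Phi_F(0)=\frac{w(1+w^5+w^{11})}{(1+w)^2}. \]
We have $w^3\ne1$, since otherwise $\zeta$ would reduce into $\F_{16}$. Moreover,
\[ 1+\omega^5+\omega^{11}\equiv1+\sum_{m=3,7,9,11}(\zeta^m+\zeta^{-m})\pmod 2 \]
is a sum of nine roots of unity, so it is non-zero at some $\fq$.
\end{proof}

\section{A quadratic residue argument}\label{S:quadratic}

In this section we determine the $2$-division field of the obstructing curve.

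\begin{theorem}\label{T:field}
After an isogeny, we have $\delta'\sim-\pi$, that is, $K(E'[2])=L$. If $2$ has even order modulo $r$, then no curve isogenous to $E'$ has all its $2$-torsion defined over $K$.
\end{theorem}

We begin over a finite field $\F$ of odd order. For $x\in\F^\times$, let $[x]\in\F_2$ be $0$ or $1$ according as $x$ is a square or not. Put $N(W)=\#W(\F)$. We write $\maj$ for the majority value of three elements of $\F_2$.

\begin{lemma}\label{L:count}
Let $W=W(\alpha,\beta)$ be an elliptic curve over $\F$.
\begin{enumerate}[\rm(1)]
\item We have $N(W)/2\equiv[\beta][\delta]\pmod2$.
\end{enumerate}
Suppose further that $[-1]=0$.
\begin{enumerate}[\rm(1)]\setcounter{enumi}{1}
\item If $W$ is $y^2=x(x-A)(x+B)$ and $C=-A-B$, then $N(W)/4\equiv\maj([A],[B],[C])$.
\item If $\beta=z^2$ and $[\delta]=1$, then $N(W)/4\equiv[z]$.
\item If $\beta=u^2$, $\delta=-4w^2$ and $u+w\ne0$, then $\maj([u],[w],[u+w])$ depends only on $\F$ and $N(W)$.
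\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\delta$ or $\beta$ is a square, then $W$ or $\widehat W$ has full $2$-torsion. Otherwise $(0,0)$ is the only rational point of order $2$, and it is not divisible by $2$.

(2) A point of order $2$ is divisible by $2$ exactly when the differences between its $x$-coordinate and the other two roots are squares.

(3) Apply (2) to $\widehat W$. Its root differences are $\alpha\pm2z$, which have product $\delta$, and $4z$.

(4) Put $s=\alpha/2$, so that $s^2=u^2-w^2$, and put $m=[u+w]$. The root differences of $\widehat W$ are $2(s\pm u)$ and $4u$. Since $2(u+s)(u+w)=(u+w+s)^2$, their classes are $m,m,[u]$. Thus $N(W)/4\equiv m$. The root differences of $W$ are $s\pm w\sqrt{-1}$, which have product $u^2$, and $2w\sqrt{-1}$. By (2), their classes are $m,m,[w]$.

The homothety classes of lattices in $V_2(W)$ on which Frobenius acts trivially modulo $2$ form a subtree of the Bruhat--Tits tree. Up to isomorphism it depends only on $N(W)$, by Tate's isogeny theorem. It contains the adjacent vertices given by $W$ and $\widehat W$. The quotient by a point of order $2$ has full $2$-torsion exactly when the two root differences at that point have the same class. So the subtree has exactly two vertices if and only if $[u]=[w]\ne m$. The majority is $m+1$ in that case, and $m$ otherwise.
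\end{proof}

By a \emph{symbol} we mean a homomorphism $\chi:K^\times\to\F_2$. We evaluate symbols only on a fixed finitely generated group, containing the constants of Section~\ref{S:test} and the elements attached below to the curves $E'_i$ and $F'$. We identify symbols which agree on this group. By Chebotarev's theorem, each symbol is then the map $x\mapsto[x\bmod\fp]$ for a test prime $\fp$.

If $\chi(-\pi)=0$, then Lemma~\ref{L:count}(1) and \eqref{E:test} give $\chi(\beta')\chi(\delta')=0$. A group is not the union of two proper subgroups, so $\beta'$ or $\delta'$ is a square in $L$. After passing to $\widehat{E'}$ if necessary, we have $\delta'\sim-\pi$ or $\delta'\sim1$. (For $r=3$, this dichotomy appears in \cite{BBF}.) It remains to analyse the second case.

\emph{In the rest of this section, $E'$ has full $2$-torsion over $K$.} Then $\Delta'$ is a square, so inertia at $\fr$ cannot act through a group of order $4$. By Lemmas~\ref{L:reduction}(3) and~\ref{L:partner} we have $r\mid c$, so $ab$ is even by Proposition~\ref{P:parity}. Moreover, Lemma~\ref{L:count}(1) shows that
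\begin{equation}\label{E:square}
\pi_i\phi_i\text{ is a square modulo every test prime at which }[-\pi]=1.
\end{equation}

\begin{lemma}\label{L:Fprime}
For every $F=F^\pm_{ij}$, the form $f_F$ corresponds to an elliptic curve $F'$ with
\[ \beta(F')=\kappa U^2,\qquad\delta(F')=-4\kappa V^2, \]
where $U$, $V$ and $U+V$ lie in $K^\times$ and have odd valuation at every prime above $2$.
\end{lemma}

\begin{proof}
Consider first any $F$ and $\fq\mid2$ with $\Phi_F(0)\ne0$. Inertia at $\fq$ acts through the quaternion group, so Lemma~\ref{L:partner} provides $F'$. By \eqref{E:kappa}, \eqref{E:square} and Lemma~\ref{L:count}(1),
\[ \chi(\beta(F'))\,\chi(\delta(F'))=\chi(\kappa)\,\chi(-\kappa)\qquad\text{whenever }\chi(-\pi)=1. \]
The classes $-\pi,\kappa,-\kappa$ are independent modulo squares, because $\kappa$ has conjugates of both signs. The symbols taking the value $1$ on all three are exactly those taking the value $1$ on $-\pi$, $\beta(F')$ and $\delta(F')$. By linear algebra, $\beta(F')$ and $\delta(F')$ represent two distinct classes among $\kappa$, $-\kappa$ and $\pi$. These three elements are units at $\fq$, with $\cl\cdot$ equal to $1+\lambda$, $\lambda$ and $1$ respectively.

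By Lemma~\ref{L:M}, over $k$ the curve $F'$ is the twist by some $t$ of a curve $\widetilde W=W(2\tilde s,\tilde\beta)$ with $\tilde\beta$ and $\tilde\beta^*$ units, and $\Phi_{\widetilde W}=\Phi_F$. In particular $\widetilde P\widetilde Q=PQ$.

Suppose that $\epsilon=1$. Take $F=F^-_{12}$, and $\fq$ as in Lemma~\ref{L:Phi}(2). By Lemma~\ref{L:reduction}(3), $F'$ and $\widehat{F'}$ have good reduction at $\fr$. Their $2$-division fields are unramified there, so the class $\pi$ does not occur. Then $PQ=\lambda(1+\lambda)$, a contradiction.

Hence $\epsilon=0$. By Lemma~\ref{L:Phi}(1), the discussion above applies to every $F$ and every $\fq\mid2$. The equality $\widetilde P\widetilde Q=\lambda(1+\lambda)$ excludes the class $\pi$. After passing to $\widehat{F'}$ if necessary, we may write $\beta(F')$ and $\delta(F')$ as in the statement, and then $\widetilde P=1+\lambda$ and $\widetilde Q=\lambda$.

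By \eqref{E:PQ}, the element $y=(\tilde\beta^*/\tilde\beta)^{1/2}\in\overline\F_2$ is $1$ or $(1+\lambda)/\lambda$. If $y=1$, then $\Phi_{\widetilde W}(1)=0$, whereas $\Phi_F(1)=1$. So $y\ne1$ and $\tilde\beta^*/\tilde\beta\equiv\beta/\beta^*\pmod2$, where $s,\beta,\beta^*$ refer to $F$. Thus $\tilde s$ is a unit, and we may change $t$ by a unit to get $\tilde s=s$. Now $\tilde\beta\equiv\beta^*\pmod2$ and $\cl{\tilde\beta}=\cl{\beta^*}$, so $\tilde\beta\equiv\beta^*\pmod4$.

The curve $\widehat F$ is the twist of $W(2s,\beta^*)$ by $-2$, and over $k$ it has the same $3$-division field as $F'$. By Lemma~\ref{L:twist}, $v(t)$ is odd. Finally $v(U)=v(V)=v(t)$, and $v(U+V)=v(t)$ because $V/U\equiv y\ne1$.
\end{proof}

Fix $\fq\mid2$, with valuation $v$. For each $i$, write $E'_i$ as $y^2=x(x-A)(x+B)$, with $C=-A-B$ and $v(A)=v(B)\le v(C)$.

\begin{lemma}\label{L:Eprime}
The valuation $v(A)$ is even, and $v(C/A)\in\{0,2,3\}$.
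\end{lemma}

\begin{proof}
The curve $E_i'$ is the twist by $-A$ of $Y:y^2=x(x+1)(x+u)$, where $u=1+C/A$ is a unit. Put $m=v(C/A)$. Potentially good reduction gives $m\le4$. Since $v(\Delta(E_i))=4$, the degree of $k(E_i'[3])=k(E_i[3])$ is divisible by $3$. So $v(\Delta(Y))=4+2m$ is prime to $3$, and $m\in\{0,2,3\}$.

If $m\ge2$, write $u=(1+2z)^2$ in $k$. Then $\widehat Y$ is $y^2=x(x-z^2)(x-(1+z)^2)$, which is the twist by a unit of a curve of the same shape as $Y$, with $m$ replaced by $2m-4$. So in all cases $Y$ is isogenous over $k$ to a curve having an integral model with $v(\Delta)=4$, and its conductor exponent is at most $4$. If $v(A)$ were odd, the twisting character would have conductor exponent $3$, and $E_i'$ would have conductor exponent $6$. But $E_i'$ has the same conductor exponent as $E_i$, which is at most $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:field}]
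With $A,B,C$ attached to $E_i'$ as above, put $\psi(i)=-AB$ if $v(C/A)=3$, and $\psi(i)=1$ otherwise. In both cases $\psi(i)$ is a square in $K_\fq$. Let $\mathcal C$ be the set of symbols with $\chi(-1)=0$ and $\chi(\pi)=1$. We claim that
\begin{equation}\label{E:claim}
\text{for each $\chi\in\mathcal C$, at most four indices $i$ satisfy $\chi(\psi(i))=0$.}
\end{equation}

Define $m^\pm(i,\chi)=\maj(\chi(A),\chi(B),\chi(C))+\chi(\xi^\pm(i))$. If the claim fails for $\chi$, there are $i\ne j$ with $\chi(\psi(i))=\chi(\psi(j))=0$ and $m^\pm(i,\chi)=m^\pm(j,\chi)$ for both signs. Since $\kappa^+\kappa^-\sim-\pi$, we can fix the sign for which $\chi(\kappa^\pm)=0$. Let $F=F_{ij}^\pm$.

Work modulo a test prime inducing $\chi$. By \eqref{E:square}, $\pi_i\phi_i=z^2$ and $\pi_j\phi_j=z'^2$. Parts (2) and (3) of Lemma~\ref{L:count} show that $z/\xi(i)$ and $z'/\xi(j)$ both have class $m^\pm(i,\chi)$. By \eqref{E:kappa}, part (4) applies to $F$ with $(u,w)=\sqrt\kappa\,(z/\xi(i),\,z'/\xi(j))$, where the sign of $z'$ is chosen so that $u+w\ne0$. It applies to $F'$ with $(u,w)=\sqrt\kappa\,(U,V)$. Cancelling $[\sqrt\kappa]$, we obtain
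\begin{equation}\label{E:maj}
m^\pm(i,\chi)=\maj\bigl(\chi(U),\chi(V),\chi(U+V)\bigr).
\end{equation}

Now replace $\chi$ by $\chi+(v\bmod2)$. This changes no value on $-1$, $\pi$, $\kappa$ or the units $\xi$. By Lemma~\ref{L:Eprime}, it changes neither $\chi(A)$ nor $\chi(B)$, and it changes $\chi(C)$ only if $\psi=-AB$. For our two indices we then have $\chi(A)=\chi(B)$. So $m^\pm(i,\chi)$ and $m^\pm(j,\chi)$ are unchanged, and \eqref{E:maj} also holds for the new symbol. But its right side changes, by Lemma~\ref{L:Fprime}. This proves \eqref{E:claim}.

The element $\pi$ is not a square in $K_\fq$, since $\cl\pi=1$. If $2$ has even order modulo $r$, then $\fq$ is inert in $L$, so $-\pi$ is not a square there either. Hence some $\chi\in\mathcal C$ factors through $K_\fq^\times/K_\fq^{\times2}$. It vanishes on $\psi(i)$ for all $g\ge5$ indices, contradicting \eqref{E:claim}. This proves the theorem when the order is even.

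If $2$ has odd order, then $r\ge23$ and $g\ge11$. Unless $\psi(i)\sim\pm\pi$, at least half of the symbols in $\mathcal C$ vanish on $\psi(i)$. Since $g/2>4$, averaging \eqref{E:claim} over $\mathcal C$ shows that $\psi(i)\sim\pm\pi$ for some $i$. The sign is negative, because $\psi(i)$ is a square in $K_\fq$. So the quotient of $E'_i$ by $(0,0)$ has $2$-division field $K(\sqrt{-AB})=L$. Conjugating back gives the theorem.
\end{proof}

\section{A cubic residue argument}\label{S:cubic}

From now on $E'$ is chosen with $\delta'\sim-\pi$. In this section we assume that $3\mid d$.

\begin{lemma}\label{L:even}
The valuation of $\beta'$ is even at every prime $\fq\mid3$.
\end{lemma}

\begin{proof}
Let $F=F_{12}^+$, and let $\rho$ be the $2$-adic representation of $f_F$, which is unramified at $\fq$. At a test prime with $[-\pi]=1$, Lemma~\ref{L:count}(1) gives $[\pi_i\phi_i]=[\beta_i']$. With \eqref{E:kappa} it then gives $N(F)/2\equiv[\gamma\beta'_1][-\gamma\beta_2']$. So, for $\tau\in G_K\setminus G_L$, we have $\det(1-\rho(\tau))\equiv2\pmod4$ if and only if $\tau$ moves the square roots of both $\gamma\beta_1'$ and $-\gamma\beta_2'$.

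The element $4\beta'=\alpha'^2-\delta'$ is totally positive, so none of $-\pi$, $\gamma\beta_1'$, $-\gamma\beta_2'$ is a square. Neither is their product, which has odd valuation at $\fr$. Hence some $\tau$ moves all three square roots. Multiplying $\tau$ by an element of $I_\fq$ changes neither $\rho(\tau)$ nor $\tau|_L$. Therefore $I_\fq$ fixes $\sqrt{\gamma\beta_1'}$.
\end{proof}

\begin{proposition}\label{P:cubic}
For each $j\in\{2,\dots,g\}$ there are integers $x,y$ such that
\[ \frac{\pi_1\eta_j}{\pi_j\eta_1}\,(\Delta_1')^{x}(\Delta_j')^{y} \]
is a cube in $K_\fq$ for every $\fq\mid3$.
\end{proposition}

\begin{proof}
Put $u=\pi_1\eta_j/\pi_j\eta_1$, $F=F^+_{1j}$ and $K'=K(\mu_3)$. The Frey curves satisfy
\begin{equation}\label{E:disc}
\frac{\Delta(F)\Delta(E_j)}{\Delta(E_1)}=u\Bigl(\frac{-4\pi_j^2\phi_j}{\gamma\pi_1}\Bigr)^3.
\end{equation}
Let $\rho_1,\rho_j,\rho$ be the mod $3$ representations of $E_1'$, $E_j'$ and $f_F$. They map $G_{K'}$ into $\SL_2(\F_3)$. Recall that the quaternion subgroup $Q_8$ is normal of index $3$, and that the elements of trace zero are those of $Q_8\setminus\{\pm1\}$. The preimages of $Q_8$ correspond to the extensions of $K'$ generated by cube roots of $\Delta_1'$, of $\Delta_j'$, and of some $\Delta_f\in K'^\times$.

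Let $\fq\mid3$. Since $3\mid a+b$, the curve $F$ is supersingular at $\fq$. Taking $\fq$ as a test prime gives $3\mid a_\fq(f_F)$. By \cite{Sk}, the $3$-adic representation of $f_F$ is crystalline at $\fq$, with Frobenius polynomial $T^2-a_\fq(f_F)T+N\fq$. By \cite{Br} it comes from a $3$-divisible group of height $2$ and dimension $1$, which is connected because this polynomial has no unit root. As $K_\fq/\Q_3$ is unramified, $\rho(I_\fq)$ is a non-split Cartan subgroup \cite[\S1.9]{Se}. The normalizer of this subgroup is a $2$-group, so $\Delta_f$ is a cube in every completion of $K'$ above $3$. It therefore suffices to show that $u$ lies in the group generated by $\Delta_1'$, $\Delta_j'$, $\Delta_f$ and $K'^{\times3}$.

Suppose not. Then some $\tau_0\in G_{K'}$ moves $u^{1/3}$ and has image in $Q_8$ under all three representations. Replacing $\tau_0$ by $\tau_0^4$, we may assume that these images are trivial.

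Let $H\subset G_{K'}$ be the subgroup fixing the cube roots of $u,\Delta_1',\Delta_j',\Delta_f$. It contains all cubes in $G_{K'}$. Each of $\rho_1(G_{K'})$ and $\rho_j(G_{K'})$ contains an element of order $4$. Indeed, in view of Lemma~\ref{L:partner}, this follows from Lemma~\ref{L:reduction}(3) if $r\nmid c$, and from Proposition~\ref{P:parity} and Lemma~\ref{L:four} if $r\mid c$. So the preimages of $\{\pm1\}$ under $\rho_1$ and $\rho_j$ meet $H$ in proper subgroups, and we can choose $\tau_1\in H$ outside both.

Since $E_1'$ and $E_j'$ have multiplicative reduction at $\fq$, the group $I_\fq\cap G_{K'}$ acts unipotently under $\rho_1$ and $\rho_j$. Its image under $\rho$ is cyclic of order $4$. Multiplying $\tau_1$ by a cube from this group if necessary, we may assume that $\rho(\tau_1)\ne\pm1$ as well.

Now $\tau_0\tau_1$ has trace zero in all three representations, and it moves $u^{1/3}$. Let $\fp$ be a test prime with this Frobenius. Then $N\fp\equiv1\pmod3$, and by \eqref{E:test} Frobenius has trace zero on $E_1[3]$, $E_j[3]$ and $F[3]$. So the three discriminants in \eqref{E:disc} are cubes modulo $\fp$, while $u$ is not. This is a contradiction.
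\end{proof}

We restate this in additive terms. Let $\sigma_\ell\in\Gal(L/\Q)$ be given by $\zeta\mapsto\zeta^\ell$. For a prime $\fQ\mid3$ of $L$ and $x=3^mu\in L_\fQ^\times$ with $u$ a unit, define $D_\fQ(x)\in\calO_L/\fQ$ by
\[ u^3/\sigma_3(u)\equiv1+3D_\fQ(x)\pmod9. \]
The homomorphism $D_\fQ$ kills cubes, roots of unity and $1+9\calO_\fQ$, and it maps $\Q_3^\times$ into $\F_3$. Together these maps give a Galois equivariant homomorphism $D:L^\times\to\calO_L/3$. From $\sigma_3\pi=\pi(\pi-3)^2$ and $\sigma_3\eta=\eta(\eta-3)^2$ we find
\[ R:=D(\pi/\eta)=\frac2\pi-\frac2\eta=\frac{\omega}{1-\omega^2}=-\zeta\,\frac{\zeta^4-1}{\zeta^6-1}. \]

\begin{lemma}\label{L:R}
The conjugates $R_1,\dots,R_g$ are distinct. An affine $\F_3$-subspace of $\calO_L/3$ of dimension $m$ contains at most $2^m$ of them.
\end{lemma}

\begin{proof}
For $i\ne j$, the difference $R_i-R_j$ is a unit times $1+\omega_i\omega_j$. This is a sum of five distinct $r$th roots of unity, so it is non-zero modulo $3$. Writing $\zeta^4$ as a power of $\zeta^6$ shows that $-R$ is a sum of distinct $r$th roots of unity. So in the basis $\zeta,\dots,\zeta^{r-1}$, the coordinates of all the $R_i$ lie in one two-element set. An affine subspace of dimension $m$ projects injectively onto some $m$ coordinates.
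\end{proof}

\begin{corollary}\label{C:cubic}
Let $h=\delta'/\beta'$. Then $R=\pm D(h)+c_0$ for some $c_0\in\F_3$. In particular, no non-trivial element of $\Gal(K/\Q)$ fixes $D(h)$.
\end{corollary}

\begin{proof}
Put $Z=D(\Delta')$. Since $\Delta'=16\beta'^3h$, we have $Z-D(h)\in\F_3$. By Proposition~\ref{P:cubic}, $\sigma R-R\in\F_3Z+\F_3\sigma Z$ for all $\sigma\in\Gal(K/\Q)$. As $g\ge5$, Lemma~\ref{L:R} shows that the conjugates of $Z$ span a space of dimension at least $3$. So if $\sigma$ generates $\Gal(K/\Q)$, then $Z,\sigma Z,\sigma^2Z$ are independent. Write $\sigma R-R=xZ+y\,\sigma Z$. Then
\[ \sigma^2R-R=xZ+(x+y)\sigma Z+y\,\sigma^2Z, \]
which forces $x=-y$. So $R-yZ$ is Galois invariant, and lies in $\F_3$. Finally $y\ne0$, because the conjugates of $R$ are distinct.
\end{proof}

\section{A root of unity argument}\label{S:proof}

We now prove the theorems of the introduction. Since $\delta'\sim-\pi$, the curve $E'$ is $y^2=x(x-z)(x-\bar z)$ with $z\in L$. Put $\nu=z/\bar z$. Then
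\[ \nu\bar\nu=1,\qquad h=\frac{\delta'}{\beta'}=\frac{(1-\nu)^2}{\nu},\qquad j(E')=256\,\frac{(1+h)^3}{h}. \]
At a prime not dividing $2$, the reduction of $E'$ is potentially good if and only if $h$ is a unit. So $h$ and $\nu$ are units away from $2rd$, and $h$ is not a unit at any prime dividing $d$. Moreover, $\nu$ is a unit at every prime fixed by complex conjugation. These are the primes above $r$ and above the primes of even order modulo $r$. Hence
\begin{equation}\label{E:support}
\nu\text{ is a unit away from the primes above }\Sigma.
\end{equation}

\begin{lemma}\label{L:kronecker}
Let $x\in L$ satisfy $x\bar x=1$. If $\sigma\in\Gal(L/\Q)$ has odd order and fixes the ideal $(x)$, then $\sigma x/x\in\mu_r$.
\end{lemma}

\begin{proof}
The quotient is a unit of absolute value $1$ at every complex place. By Kronecker's theorem it lies in $\pm\mu_r$. So $\sigma(x^r)=\pm x^r$, and the sign is positive because $\sigma$ has odd order.
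\end{proof}

When $3\mid d$, Lemma~\ref{L:even} shows that $v_\fQ(h)$ is even and non-zero at each $\fQ\mid3$. So each such prime is of one of two types for $\nu$, and likewise for each conjugate of $\nu$:
\begin{enumerate}[(I)]
\item $\nu\equiv1\pmod\fQ$;
\item $|v_\fQ(\nu)|\ge2$ and $h\in\nu^{\mp1}(1+9\calO_\fQ)$, where $\pm$ is the sign of $v_\fQ(\nu)$.
\end{enumerate}

\begin{lemma}\label{L:stabilizer}
If $3\mid d$, then no $\sigma\ne1$ of odd order fixes the ideal $(\nu)$.
\end{lemma}

\begin{proof}
Otherwise $\sigma\nu/\nu\in\mu_r$, and each $\fQ\mid3$ has the same type for $\nu$ and $\sigma\nu$. If some $\fQ$ is of type (I), then $\sigma\nu/\nu\equiv1\pmod\fQ$, so $\sigma\nu=\nu$ and $\sigma h=h$. If all are of type (II), then $\sigma h/h\in\mu_r(1+9\calO_\fQ)$ for every $\fQ\mid3$. Either way $\sigma$ fixes $D(h)$. As $\sigma$ acts non-trivially on $K$, this contradicts Corollary~\ref{C:cubic}.
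\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
In case (a), $\nu\ne1$ is a root of unity by \eqref{E:support} and Kronecker's theorem. Then $h$ is a unit away from $2r$, which is impossible for $d>1$.

In case (b) we may assume that $\Sigma$ is not empty. Since $\Gal(L/\Q)$ is cyclic, it has an element of odd prime order lying in the decomposition group of every prime of $\Sigma$. This element fixes $(\nu)$, contrary to Lemma~\ref{L:stabilizer}.

In case (c), it remains to treat $\Sigma=\{2,3\}$ when the orders $f_2$ and $f_3$ of $2$ and $3$ are odd and coprime. Both are at least $3$. We first show that $f_2\le30$.

By Lemma~\ref{L:stabilizer} applied to $\sigma_2$, some $\fQ\mid3$ is of type (II) for $\nu$. We work in $L_\fQ$. Modulo $\fQ$ the element $\omega$ has degree $f_3\ge3$ over $\F_3$, so $\omega/(1-\omega^2)\notin\F_3$. By Corollary~\ref{C:cubic}, $D_\fQ(\nu)=\mp D_\fQ(h)\notin\F_3$.

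Let $\sigma$ be a power of $\sigma_2$. Then $x=\sigma\nu/\nu$ is a unit away from $3$, so $\sigma_3x/x=\zeta^{2m}$ for some $m$ by Lemma~\ref{L:kronecker}. Thus $\zeta^{-m}x$ is fixed by $\sigma_3$, and
\[ \sigma\nu\in\mu_r\,\Q_3^\times\,\nu,\qquad D_\fQ(\sigma\nu)\in D_\fQ(\nu)+\F_3. \]
We count the possible values of $D_\fQ(\sigma h)$. If $\fQ$ is of type (II) for $\sigma\nu$, the value lies in $\pm D_\fQ(\nu)+\F_3$, which has $6$ elements. If it is of type (I), then $v_\fQ(1-\sigma\nu)=1$, because $D_\fQ(\sigma\nu)\ne0$. The value then depends only on $\sigma\nu$ modulo $27$. Any two such $\sigma\nu$ differ by a factor in $\mu_r\Q_3^\times\cap(1+3\calO_\fQ)=1+3\Z_3$, so they give at most $9$ values.

By Corollary~\ref{C:cubic}, $\sigma R$ takes at most $15$ values modulo $\fQ$. The $f_2$ elements $\sigma\omega$ are distinct modulo $\fQ$, and $T/(1-T^2)$ has degree $2$. Hence $f_2\le30$.

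Since $f_3$ is odd, $3$ is a square modulo $r$, so $r\equiv\pm1\pmod{12}$. The primes dividing $2^f-1$ for some odd $f\le29$ are
\[ 7,\ 31,\ 89,\ 127,\ 151,\ 233,\ 8191,\ 131071,\ 178481,\ 524287, \]
which are congruent to $\pm5$ modulo $12$, and those in the following table.
\[
\begin{array}{c|ccccccccc}
r&73&23&337&47&601&1801&262657&1103&2089\\ \hline
f_2&9&11&21&23&25&25&27&29&29\\
\text{odd part of }(r-1)/f_2&1&1&1&1&3&9&19&19&9
\end{array}
\]
The order $f_3$ divides the entry in the last row. So $r$ divides $3^9-1=2\cdot13\cdot757$ or $3^{19}-1=2\cdot1597\cdot363889$. No prime in the table does, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For $r=5$ and $r=7$, see \cite{BCDF} and \cite{DarmonII}. For $r\ge11$, the first assertion follows from Theorem~\ref{T:general}(c) with $d=3$. For each prime $p\le B(r)$ we have $2/r+1/p<1$, so there are finitely many primitive solutions with exponent $p$ by Darmon and Granville \cite[Theorem 2]{DG}. Thus only finitely many pairs $(a,b)$ occur as $n\ge2$ varies. Since $|a^r+b^r|\ne3$, we have $|c|>1$, so each pair occurs for only finitely many $n$.
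\end{proof}

\section{A remark on the equation $x^r+y^r=z^p$}\label{S:one}

For $d=1$, the trivial solution $(1,0,1)$ obstructs the method, but one can still exclude solutions satisfying local conditions. For large $p$, Mocanu \cite{Mo} excludes even $c$ for many primes $r<150$. Billerey, Chen, Dieulefait and Freitas \cite{Legendre} exclude odd $c$ divisible by $r$ when $r<3000$ and $2$ is inert in $K$. Their proof, like ours, studies the obstructing newform in a fixed residual characteristic. The next theorem applies to infinitely many $r$, including all $r\ge11$ with $r\equiv\pm3\pmod8$. It does not cover the primes in \cite{Legendre} modulo which $2$ has odd order.

\begin{theorem}
Let $r\ge11$ be a prime modulo which $2$ has even order. If $p$ is a prime exceeding an effectively computable constant depending on $r$, then every non-trivial primitive solution $(a,b,c)$ of $x^r+y^r=z^p$ satisfies $\gcd(c,2r)=1$.
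\end{theorem}

\begin{proof}
Otherwise Sections~\ref{S:test}--\ref{S:quadratic} apply with $d=1$, and $j(E')$ is not integral. By \eqref{E:support}, we have $\nu=\pm\zeta^m\ne1$. If $\nu=-\zeta^m$, then $h$ is $-4$ or a unit, so $j(E')$ is integral. If $\nu=\zeta^m$, then $h=-\pi_m\sim\delta'$. So $\beta'$ is a square and $\widehat{E'}$ has full $2$-torsion over $K$, contrary to Theorem~\ref{T:field}.
\end{proof}

\end{document}
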